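\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cf}{\operatorname{cf}}
\newcommand{\otp}{\operatorname{otp}}
\newcommand{\Lim}{\operatorname{Lim}}
\newcommand{\up}{\operatorname{up}}
\newcommand{\sm}{\setminus}
\newcommand{\MM}{\mathcal M}
\newcommand{\HH}{\mathcal H}
\newcommand{\gA}{\mathfrak A}
\newcommand{\gN}{\mathfrak N}

\begin{document}

\title{PCF structures of every height below $\omega_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A PCF structure is a compact scattered topology on an ordinal
$\vartheta+1$ with the properties of the pcf operator that are used in
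Shelah's proof of $2^{\aleph_\omega}<\aleph_{\omega_4}$ for strong limit
$\aleph_\omega$, including countable tightness and the club property.
That proof gives $\vartheta<\omega_4$, while the known constructions
reach only $\vartheta<\omega_3$. We show that it is consistent that there
is a PCF structure on $\vartheta+1$ for every infinite
$\vartheta<\omega_4$. Hence Shelah's bound is optimal for these axioms.

All the structures are derived from a single space of height $\omega_3$,
which is added by a cardinal preserving forcing with finite conditions.
\end{abstract}

\maketitle

\section{Introduction}

For a locally compact scattered Hausdorff (LCS) space $X$, let
$I_\alpha(X)$ be its $\alpha$th Cantor--Bendixson level. The points of
$I_\alpha(X)$ have \emph{rank} $\alpha$, and the \emph{height} of $X$ is
the least $\alpha$ with $I_\alpha(X)=\emptyset$.

Suppose that $\aleph_\omega$ is a strong limit and
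$2^{\aleph_\omega}=\aleph_{\vartheta+1}$. If $\alpha\le\vartheta$ is
identified with $\aleph_{\alpha+1}$, then pcf becomes the closure operator
of a topology of the following kind.

\begin{definition}\label{df:pcf}
Let $\vartheta\ge\omega$. A \emph{PCF structure} on $\vartheta+1$ is a
compact Hausdorff topology, together with clopen sets $B_\alpha$ for
$\alpha\le\vartheta$, such that
\begin{enumerate}[(1)]
\item $\max B_\alpha=\alpha$;
\item $\omega$ is dense, and the closure of an interval is an interval;
\item the topology is countably tight;
\item if $\cf\alpha>\omega$, then $B_\alpha$ contains a club subset of
$\alpha$.
\end{enumerate}
\end{definition}

Shelah derives $\vartheta<\omega_4$ from these properties and club
guessing (see \cite{Sh,BM}). Can they give a better bound? Jech and Shelah
\cite{JS} began the study of this question by considering
$\vartheta=\omega_1$; see also \cite{Fo}. Ruyle \cite{R} forced a PCF
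structure of height $\omega_2$. Er-rhaimini and Veli\v ckovi\'c \cite{EV}
obtained all heights below $\omega_3$. Even without (3) and (4), the
published constructions of LCS spaces with countable levels stop below
$\omega_3$ (see \cite{BS,M,MS2} and the discussion in \cite{JSSS}).

We prove the following result.

\begin{theorem}\label{tm:main}
If ZFC is consistent, then it is consistent that there is a PCF structure
on $\vartheta+1$ for every $\vartheta$ with $\omega\le\vartheta<\omega_4$.
\end{theorem}

The theorem concerns the axioms only, and says nothing about the possible
values of $2^{\aleph_\omega}$. Some formulations, such as that of
\cite{JS}, also ask that $\alpha\in B_\beta$ imply
$B_\alpha\subset B_\beta$. The passage from (1)--(4) to
$\vartheta<\omega_4$ does not use this, and we do not obtain it.

Our starting point is the method of Mart\'\i nez and Soukup \cite{MS},
which builds on \cite{M}. They force one space from which all the required
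spaces are then extracted. In their conditions, a point below another one
must pass through prescribed intermediate levels, read off from a tree of
intervals, and two conditions are amalgamated by adding new points. We
keep this plan, but the intermediate levels are now prescribed by
Todorcevic's walks \cite{T} and by finitely many countable models.

The clubs in (4) are added at the same time, by forbidding intervals as in
Friedman \cite{Fr} and Mitchell \cite{Mi}. The use of a square sequence to
control intersections of models comes from \cite{Mi,GK}. The idea of
letting a countable model act on ordinals in its hull comes from
\cite{MV}. Side conditions were used for spaces of height $\omega_2$ in
\cite{VV}.

The space that we force is described in the next definition.

\begin{definition}\label{df:good}
An LCS space $X$ of height $\omega_3$ with countably infinite levels is
\emph{good} if there are points $x_\alpha\in I_\alpha(X)$ and compact open
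sets $U(x)\ni x$, all of whose other points have smaller rank than $x$,
such that
\begin{enumerate}[(G1)]
\item the one-point compactification of $X$ is countably tight;
\item if $\cf\alpha>\omega$, then $x_\eta\in U(x_\alpha)$ for club many
$\eta<\alpha$;
\item if $x\in I_{\alpha+1}(X)$, then $U(x)\sm\{x\}$ is the disjoint union
of the sets $U(z)$ with $z\in U(x)\cap I_\alpha(X)$.
\end{enumerate}
\end{definition}

Since the hypotheses of the next theorem hold in $L$, it gives
Theorem~\ref{tm:main} when combined with Proposition~\ref{pr:lift}.

\begin{theorem}\label{tm:force}
Assume GCH, $\square_{\omega_1}$ and $\square_{\omega_2}$. Then there is a
cardinal preserving poset $P$ which adds a good space.
\end{theorem}

The proposition is a variant of the lifting arguments of \cite{So,EV}.

\begin{proposition}\label{pr:lift}
If there is a good space, then there is a PCF structure on $\vartheta+1$
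whenever $\omega\le\vartheta<\omega_4$.
\end{proposition}

\begin{proof}
Call a compact, scattered, countably tight space a \emph{$\delta$-space}
if it has the following properties. Its levels below $\delta$ are
countably infinite, and level $\delta$ is a singleton. There are
distinguished points $x_\alpha$ of rank $\alpha$ for $\alpha\le\delta$.
Whenever $\cf\alpha>\omega$, some clopen set whose only point of rank
$\ge\alpha$ is $x_\alpha$ contains $x_\eta$ for club many $\eta<\alpha$.

Take the sum of $n+1$ copies of a $\delta$-space, and enumerate its
$\alpha$th level by the ordinals $\omega\alpha+k$, starting with the point
$x_\alpha$ of the first copy. This gives a PCF structure on
$\vartheta+1$ for $\vartheta=\omega\delta+n$. For (2), note that a
cofinite part of a level accumulates to every point of higher rank. So it
suffices to construct $\delta$-spaces by induction on $0<\delta<\omega_4$.

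The case $\delta=1$ is trivial. At successor steps take the one-point
compactification of the sum of $\omega$ copies of the previous space.

Let $\delta$ be a limit ordinal and $\mu=\cf\delta$. Choose a continuous
increasing sequence $\langle\delta_\alpha:\alpha\le\mu\rangle$ from $0$ to
$\delta$, and write $\delta_{\alpha+1}=\delta_\alpha+\varepsilon_\alpha$.
Let $X$ be good, and let $Y$ be the one-point compactification of
$\bigcup_{\alpha<\mu}I_\alpha(X)$. By (G1), $Y$ is a continuous image of a
countably tight compact space, so it is countably tight.

For $x\in I_{\alpha+1}(Y)$ let $Z_x$ be an $\varepsilon_\alpha$-space
whose set of isolated points is $U(x)\cap I_\alpha(Y)$. Define
$f_x:Y\sm\{x\}\to Z_x\sqcup\{*\}$ by sending $U(z)$ to $z$ for each such
isolated point $z$, and sending $Y\sm U(x)$ to $*$. This map is continuous
by (G3). Let $Y'$ be the closure of
$\{(y,\langle f_x(y)\rangle_x):y\in I_0(Y)\}$ in
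$Y\times\prod_x(Z_x\sqcup\{*\})$, and let $g:Y'\to Y$ be the projection.

A neighbourhood of $x$ includes all but finitely many of the sets $U(z)$.
So the fibre over $x$ is a copy of the derived set of $Z_x$. The fibres
over points of non-successor rank are singletons. A compact space which
maps onto a countably tight compact space with countably tight fibres is
countably tight \cite[3.12.8]{E}, so $Y'$ is countably tight.

By induction on the rank $\alpha$ of $y$, the set $g^{-1}U(y)$ has no
point of rank above $\delta_\alpha$ and exactly one of rank
$\delta_\alpha$, which lies over $y$. At a successor step, observe that
the $\delta_\alpha$th derivative of $g^{-1}U(x)$ is homeomorphic to $Z_x$.
At a limit step, observe that every neighbourhood of $y$ meets all lower
levels. Thus the levels of $Y'$ have the required sizes.

At level $\delta_\alpha$, for $\alpha$ not a successor, distinguish the
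point over $x_\alpha$, where $x_\mu$ is the top of $Y$. At the levels in
$(\delta_\alpha,\delta_{\alpha+1}]$, use the distinguished points of the
fibre over $x_{\alpha+1}$. The clubs are supplied by (G2) and by the
spaces $Z_{x_{\alpha+1}}$.
\end{proof}

\begin{problem}
Is it consistent that there is a PCF structure on $\omega_3+1$ in which
$\alpha\in B_\beta$ implies $B_\alpha\subset B_\beta$?
\end{problem}

\section{Proof of Theorem \ref{tm:force}}

Fix a $\square_{\omega_1}$-sequence $\langle c_\alpha\rangle$ and a
$\square_{\omega_2}$-sequence $\langle C_\alpha:\alpha<\omega_3\rangle$.
We arrange that $C_{\alpha+1}=\{\alpha\}$ and that $C_\alpha=\alpha$ for
limit $\alpha\le\omega_2$. Put $\theta_\alpha=\otp C_\alpha\le\omega_2$,
and let $C_\alpha(i)$ be the $i$th element of $C_\alpha$. Write
$\Lim C_\alpha$ for the set of limit points of $C_\alpha$ below $\alpha$.
Thus $C_\gamma=C_\alpha\cap\gamma$ for $\gamma\in\Lim C_\alpha$.

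The \emph{walk} from $\beta$ to $\xi\le\beta$ has \emph{steps}
$\beta=\beta_0>\dots>\beta_n=\xi$, where
$\beta_{k+1}=\min(C_{\beta_k}\sm\xi)$. Let $d$ be Todorcevic's function
$\rho$. That is, $d(\beta,\beta)=0$ and, for $\xi<\beta$,
\[
d(\xi,\beta)=\max\bigl\{\otp(C_\beta\cap\xi),\ d(\xi,\min(C_\beta\sm\xi)),\
d(\eta,\xi):\eta\in C_\beta\cap[\Lambda,\xi)\bigr\},
\]
where $\Lambda=\max(\{0\}\cup(\Lim C_\beta\cap(\xi+1)))$. We use two facts
from \cite[Chapter 7]{T}:
\begin{enumerate}[(D1)]
\item $d(\xi,\beta)\le\max\{d(\xi,\gamma),d(\gamma,\beta)\}$ for
$\xi\le\gamma\le\beta$;
\item $|\{\xi\le\beta:d(\xi,\beta)\le\nu\}|\le\omega_1$ for
$\nu<\omega_2$.
\end{enumerate}
If $\gamma\in\Lim C_\beta$, the definitions give
$d(\gamma,\beta)=\theta_\gamma$. Moreover, for $\xi<\gamma$ we have
$d(\xi,\gamma)=d(\xi,\beta)$, and the walks from $\gamma$ and from $\beta$
to $\xi$ differ only in their first steps.

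Let $\xi<\gamma\le\beta$. The steps $\ge\gamma$ of the walk from $\beta$
to $\xi$ are steps of the walk from $\beta$ to $\gamma$. We say that the
walk from $\beta$ to $\xi$ is \emph{routed by $\gamma$} if it has a step
$\beta'$ with $\gamma\in\Lim C_{\beta'}\cup\{\beta'\}$. In that case its
steps below $\gamma$ are those of the walk from $\gamma$ to $\xi$, and
$d(\xi,\gamma)\le d(\xi,\beta)$. If also $\cf\gamma=\omega_2$, then
$\gamma$ itself is a step.

Let $\gA$ be $H(\omega_3)$ with $\in$, a well-ordering and the two square
sequences. A set is \emph{elementary} if it is the trace on $\omega_3$ of
an elementary submodel of $\gA$. Intersections of elementary sets are
elementary. For countable elementary $K$ put $\delta_K=K\cap\omega_1$.

\begin{definition}
Let $K$ be elementary, $\sigma=\sup K$ and $\tau=\sup(K\cap\omega_2)$. We
call $K$ a \emph{model} if $\theta_\sigma=\tau$, we have
$C_\sigma(i)\in K\iff i\in K$ for $i<\tau$, and one of the following
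holds:
\begin{enumerate}[(i)]
\item $K$ is countable, $c_\tau\subset K$ and $\otp c_\tau=\delta_K$;
\item $|K|=\omega_1$, $\tau\subset K$ and $\cf\tau=\omega_1$.
\end{enumerate}
Let $\chi$ be large. We call $\gN\prec\langle H(\chi),\in,<^*\rangle$
\emph{suitable} if $\gA\in\gN$ and one of the following holds: $\gN$ is
countable and $\gN\cap\omega_3$ is a model; $|\gN|=\omega_1$,
${}^\omega\gN\subset\gN$ and $\gN\cap\omega_3$ is a model; or
$|\gN|=\omega_2$ and ${}^{\omega_1}\gN\subset\gN$.
\end{definition}

Every element of $H(\chi)$ belongs to suitable structures of all three
sizes. Indeed, by GCH it belongs to a suitable $\gN_2$ of size $\omega_2$.
Intersect $\gN_2$ with a countably closed elementary submodel of size
$\omega_1$ containing $\gN_2$, to get $\gN_1$. Intersect $\gN_1$ with a
countable elementary submodel containing $\gN_1$, to get $\gN_0$. In both
steps we include $\gA$ and the given element. The requirements at the
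suprema follow from the coherence of the square sequences.

\begin{lemma}\label{lm:basic}
Let $S$ be elementary.
\begin{enumerate}[\rm(a)]
\item Let $\xi\notin S$ and $\xi<\beta\in S$. Then $\gamma=\min(S\sm\xi)$
has uncountable cofinality, and the walk from $\beta$ to $\xi$ is routed
by $\gamma$ at a step belonging to $S$.
\item Let $\gamma\in S$ be a limit ordinal, $\xi<\gamma$ and
$i=\otp(C_\gamma\cap\xi)\notin S$. Then
$\min(S\sm\xi)=C_\gamma(\min(S\sm i))$, where
$C_\gamma(\theta_\gamma)$ means $\gamma$.
\item If $\gamma$ is a limit point of a model $K$, then so is
$\theta_\gamma$, and $C_\gamma(i)\in K\iff i\in K$ for $i<\theta_\gamma$.
If $\gamma$ is a limit point of finitely many models, then their
intersection is cofinal in $\theta_\gamma$ and in $\gamma$.
\item Let $K,M$ be countable models. If $\gamma\notin M$ is a limit point
of both, then $\delta_M\le\delta_K$ and $M\cap\theta_\gamma\subset K$. If
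$\delta_K<\delta_M$, then $K\cap M$ is definable in $\gA$ from elements of
$M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first assertion is standard. Let $\beta'$ be the last step in $S$.
If $\beta'>\gamma$, then $\min(C_{\beta'}\sm\gamma)\in S$ is not the next
step, so $C_{\beta'}$ meets $[\xi,\gamma)$. As
$\sup(C_{\beta'}\cap\gamma)\in S$, this supremum is $\gamma$.

(b) The ordinal $j=\min(S\sm i)$ is a limit. Every
$\eta\in S\cap[\xi,\gamma)$ has $\otp(C_\gamma\cap\eta)\in S\sm i$, so
$\eta\ge C_\gamma(j)$.

(c) If $\gamma\in K$, use elementarity. If $\gamma=\sup K$, use the
definition of a model. Otherwise $\gamma\in\Lim C_{\min(K\sm\gamma)}$, and
we use elementarity again. The same three cases show the following for a
limit point $\theta<\omega_2$ of a countable model $K$: we have
$c_\theta\subset K$, with $\otp c_\theta<\delta_K$ if $\theta\in K$ and
$\otp c_\theta=\delta_K$ otherwise. An uncountable model with limit point
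$\theta$ includes $\theta$. This gives the second assertion.

(d) Here $\theta=\theta_\gamma\notin M$ is a limit point of both models,
so $\delta_M=\otp c_\theta\le\delta_K$. For $\zeta\in c_\theta$, the least
surjection $\omega_1\to\zeta$ shows that $M\cap\zeta\subset K$.

Now let $\delta_K<\delta_M$ and $m=K\cap M\cap\omega_2$. By what we have
just proved, $\tau=\sup m$ and $\gamma=\sup(K\cap M)$ belong to $M$. The
set $m$ is the union of the images of $\delta_K$ under the least
surjections $\omega_1\to\zeta$, for $0<\zeta\in c_\tau$. The set $K\cap M$
is the union of the images of $m$ under the least surjections
$\omega_2\to C_\gamma(i)$, for $0<i\in m\cap\theta_\gamma$.
\end{proof}

For elementary $S$ put $d_S(\alpha)=d(\alpha,\min(S\sm\alpha))$, and put
$d_S(\alpha)=\infty$ if $S\subset\alpha$. By Lemma~\ref{lm:basic}(a),
$d_S(\alpha)\le d(\alpha,\beta)$ for all $\beta\in S\sm\alpha$. By (D2),
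\begin{equation}\label{eq:unc}
\text{if $\omega_1\subset S$ and $d_S(\alpha)<\nu\in S\cap\omega_2$, then
$\alpha\in S$.}
\end{equation}

\begin{lemma}\label{lm:hull}
Let $K$ be a model and $\beta\notin K$ a limit ordinal with
$\nu=d_K(\beta)<\theta_\beta$. If $C_\beta(\nu)<\gamma<\beta$, then
$K\cap[\gamma,\beta)=\emptyset$, and $\beta$ is a step of the walk from
$\min(K\sm\gamma)$ to $\gamma$.
\end{lemma}

\begin{proof}
Let $\beta'>\beta$ be a step of the walk from $\beta_0=\min(K\sm\beta)$ to
$\beta$. Then $d(\beta,\beta')\le\nu<\theta_\beta$, so
$\beta\notin\Lim C_{\beta'}$. If $C_{\beta'}\cap\beta\neq\emptyset$, its
maximum $\eta$ satisfies $\otp(C_\beta\cap\eta)\le d(\eta,\beta)\le\nu$.
Hence $C_{\beta'}$ misses $[\gamma,\beta)$, and the walk from $\beta_0$ to
$\gamma$ passes through $\beta$. Finally, $K\cap C_{\beta_0}$ is cofinal
in $K\cap\beta$, so $K$ misses $[\gamma,\beta)$.
\end{proof}

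\begin{definition}
Let $\MM$ be a finite set of models. A finite set $a\subset\omega_3$ is
\emph{full} for $\MM$ if $0,\omega_2\in a$, all members of $\MM$ are
bounded below $\max a$, and the following holds for every nonzero
$\alpha\in a$, with predecessor $\alpha^-$ in $a$. Either
$\alpha=\alpha^-+1$, or $\alpha$ is a limit ordinal,
$\alpha^-=C_\alpha(i_\alpha)$ for some $i_\alpha$, and
\begin{enumerate}[(F1)]
\item each $S\in\MM\cup\{C_\beta:\beta\in a\}$ either misses
$[\alpha^-,\alpha)$, or contains $\alpha^-$ and has $\alpha$ as a limit
point;
\item each $K\in\MM$ either misses $[i_\alpha,\theta_\alpha)$, or contains
$i_\alpha$ and has $\theta_\alpha$ as a limit point.
\end{enumerate}
\end{definition}

Every finite set is included in a full set $a$. We may also require that
$f(\alpha)\subset a$ for $\alpha\in a$, where $f$ is a given function with
$f(\alpha)\in[\alpha]^{<\omega}$. To see this, choose the elements of $a$
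in decreasing order. At a limit $\alpha$, use Lemma~\ref{lm:basic}(c) to
take $i_\alpha$ so large that (F1) and (F2) hold and no required ordinal
is skipped.

By (F1), a full set is closed under $\xi\mapsto\min(S\sm\xi)$ for the sets
$S$ mentioned there, and hence under walks. Moreover, the walk from
$\beta\in a$ to $\xi\notin a$ is routed by $\min(a\sm\xi)$.

We need three more notions before defining the poset.

We say that $\gamma$ \emph{separates} $\xi$ from $\alpha$, with respect to
$\MM$, if $\xi<\gamma<\alpha$ and one of the following holds: $\gamma$ is
a step of the walk from $\alpha$ to $\xi$; or $\gamma=\min(K\sm\xi)$ for
some $K\in\MM$ with $\alpha\in K$. For uncountable $K$ the second case is
included in the first, since then $\cf\gamma=\omega_2$.

A \emph{hole} is a triple $(\alpha,\xi,\zeta)$ with $\cf\alpha>\omega$ and
$\xi<\zeta<\theta_\alpha$. It \emph{covers} the indices in $(\xi,\zeta]$
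for $\alpha$. A model $K$ \emph{sees} this hole if $d_K(\alpha)<\nu$ for
some $\nu\in K\cap(\xi,\zeta]$. The hole \emph{respects} $K$ if either $K$
does not see it or $\alpha,\xi,\zeta\in K$.

Let $a$ be finite with $0\in a$, and let $\beta\notin a$ have uncountable
cofinality. Let $\zeta_a(\beta)$ be the largest $i$ with
$C_\beta(i)\le\max(a\cap\beta)$. If it exists and is positive, we call
$(\beta,0,\zeta_a(\beta))$ an \emph{initial hole over $a$}.

\begin{lemma}\label{lm:initial}
Let $K$ be a model, and let $a$ be closed under $\xi\mapsto\min(K\sm\xi)$.
Suppose that the initial hole $(\beta,0,\zeta_a(\beta))$ does not respect
$K$, and put $\gamma=\max(a\cap\beta)$. Then $\beta\notin K$, and $\beta$
is a step of the walk from $\min(K\sm\gamma)$ to $\gamma$.
\end{lemma}

\begin{proof}
If $\beta\in K$, then $\min(K\sm\gamma)\in a\cap[\gamma,\beta]$. So
$\gamma\in K$ and $\zeta_a(\beta)\in K$, and the hole respects $K$. Hence
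$\beta\notin K$. As $K$ sees the hole, $C_\beta(d_K(\beta))<\gamma$, and
Lemma~\ref{lm:hull} applies.
\end{proof}

A \emph{point} is a pair $s=(\alpha,n)\in\omega_3\times\omega$, and its
\emph{level} is $\pi(s)=\alpha$. The symbol $\bot$ stands for ``no
point''. The poset $P$ consists of all
$p=\langle a,A,u,x,\MM,\HH\rangle$ satisfying the following.
\begin{enumerate}[(P1)]
\item $a\subset\omega_3$ and $A\subset a\times\omega$ are finite, and
$0\in a$. For $\alpha\in a$, $x_\alpha$ is a point of $A$ of level
$\alpha$. $\MM$ is a finite set of models, and $\HH$ is a finite set of
holes whose first coordinates are in $a$.
\item For $s\in A$ and $\pi(s)\le\alpha<\omega_3$, $u(s,\alpha)$ is $\bot$
or a point of $A$ of level $\alpha$, and $u(s,\pi(s))=s$. We put
$u(\bot,\alpha)=\bot$.
\item If $s\in A$ and $\gamma$ separates $\pi(s)$ from $\alpha$, then
$u(s,\alpha)=u(u(s,\gamma),\alpha)$.
\item If $K,L\in\MM$, $L\cap\omega_1\subset K$, $\alpha\in L$ and
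$d_K(\alpha)<\nu\in K\cap L\cap\omega_2$, then $\alpha\in K$.
\item All holes in $\HH$, and all initial holes over $a$, respect all
$K\in\MM$.
\item Let $\beta\in a$, $\cf\beta>\omega$ and $0<i<\theta_\beta$. If no
hole in $\HH$ covers $i$ for $\beta$, then $u(x_\gamma,\beta)=x_\beta$ for
$\gamma=\min(a\sm C_\beta(i))$.
\end{enumerate}
By \eqref{eq:unc}, (P4) is a restriction only for countable $K$ and $L$.

Let $\up_p(s)$ be the set of points of the form $u_p(s,\alpha)$. We put
$q\le p$ if $a_q,A_q,x_q,\MM_q,\HH_q$ extend the corresponding parts of
$p$, and for every $s\in A_q$ the set $\up_q(s)\cap A_p$ is empty or
equals $\up_p(t)$ for some $t\in A_p$, with $t=s$ when $s\in A_p$. This
relation is transitive.

The theorem will follow from the next four lemmas.

\begin{lemma}\label{lm:ext}
Let $p\in P$, and let $a\supset a_p$ be full for $\MM_p$. Then there is
$p'\le p$ with $a_{p'}=a$ and $\MM_{p'}=\MM_p$ such that:
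\begin{enumerate}[\rm(a)]
\item for $t\in A_p$ and $\xi\in a\cap\pi(t)$, there is a new point
$t|\xi$ of level $\xi$ with $\up_{p'}(t|\xi)\cap A_p=\up_p(t)$;
\item for $t\in A_{p'}$ and $\xi\in a\cap\pi(t)$, there is $s\in A_{p'}$
of level $\xi$ with $t\in\up_{p'}(s)$;
\item the new holes are initial holes over $a_p$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lm:add}
If $\gN$ is suitable of size at most $\omega_1$ and $p\in P\cap\gN$, then
adding $\gN\cap\omega_3$ to $\MM_p$ gives an extension of $p$.
\end{lemma}

\begin{lemma}\label{lm:amalg}
Let $\gN$ be suitable and $p\in P$. If $|\gN|\le\omega_1$, assume that
$\gN\cap\omega_3\in\MM_p$. Then $p$ is $(\gN,P)$-generic.
\end{lemma}

Lemmas \ref{lm:add} and \ref{lm:amalg} show that $P$ preserves $\omega_1$
and $\omega_2$ and has the $\omega_3$-c.c. So it preserves cardinals and
cofinalities.

Let $G$ be generic, and put $X=\bigcup_{p\in G}A_p$ and
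$\up(s)=\bigcup_{p\in G}\up_p(s)$. Give $X$ the topology generated by
the sets $U(x)=\{s:x\in\up(s)\}$ and their complements. For $p\in G$ and
$x\in A_p$, the sets
\[
V_p(x)=\{s\in X:\up(s)\cap A_p=\up_p(x)\}
\]
form a clopen base at $x$. The space is Hausdorff, since $x$ is the only
point of $U(x)$ of level $\ge\pi(x)$.

To see that $U(x)$ is compact, take an ultrafilter containing it, and a
point $z$ of least level such that $U(z)$ is in the ultrafilter. If
$z\in A_p$, then $U(z)\sm V_p(z)$ is covered by the sets $U(t)$ with
$t\in A_p$ and $\pi(t)<\pi(z)$. So the ultrafilter converges to $z$.

By Lemma~\ref{lm:ext}(a), each $V_p(x)$ contains infinitely many points of
every level below $\pi(x)$. Hence $X$ is an LCS space of height
$\omega_3$, and $I_\alpha(X)$ is the countably infinite set of points of
level $\alpha$. Condition (G3) follows from (P3), because $\alpha$
separates each $\xi<\alpha$ from $\alpha+1$.

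Let $\cf\beta>\omega$. The positive indices $i<\theta_\beta$ that are not
covered for $\beta$ by any hole appearing in $G$ form a closed set. If
$M\ni\beta$ is a countable model appearing in $G$, then
$\sup(M\cap\theta_\beta)$ is in this set by (P5). So the set is unbounded
by Lemma~\ref{lm:add}. Now (P6) gives (G2).

The last lemma is (G1).

\begin{lemma}\label{lm:tight}
The space $X\cup\{\infty\}$ is countably tight.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lm:ext}]
If $\max a\notin a_p$, first add a point $x_{\max a}$ of that level,
unrelated to all other points, and count it as old. For old $t$ and
$\xi\in a\cap\pi(t)$ add a new point $t|\xi$, and put
\[
u(t|\xi,\alpha)=
\begin{cases}
t|\alpha&\text{if }\alpha\in a\cap[\xi,\pi(t)),\\
u(t,\alpha)&\text{if }\alpha\ge\pi(t),\\
\bot&\text{otherwise.}
\end{cases}
\]
Suppose that $\gamma$ separates $\xi$ from $\alpha\in a$. Then
$\gamma\in a$, and either $\gamma\le\pi(t)$ or $\gamma$ separates $\pi(t)$
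from $\alpha$. So (P3) holds.

For the remaining $\beta\in a\sm a_p$ put $x_\beta=x_\gamma|\beta$, where
$\gamma=\min((a_p\cup\{\max a\})\sm\beta)$. Add to $\HH_p$ the initial
holes over $a_p$ whose first coordinates are in $a$. Then (P5) holds, by
(P5) for $p$ and Lemma~\ref{lm:initial}. For old $\beta$, (P6) is
inherited. For new $\beta$, an uncovered index $i$ has
$C_\beta(i)>\max(a_p\cap\beta)$, and (P6) is clear.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:add}]
The new model includes $a_p$, all coordinates of the holes of $p$, and all
countable models of $p$. So (P3) and (P4) persist, and (P5) follows from
Lemma~\ref{lm:initial}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:amalg}]
Put $M=\gN\cap\omega_3$, and let $D\in\gN$ be dense and open. We may
assume that $p\in D$. We shall find $q\in D\cap\gN$ compatible with $p$.

Choose a full set $a_0\supset a_p$. If $|M|=\omega_2$, then $M$ is an
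ordinal, and we require $M\in a_0$. Put $J=a_0\cap\omega_2$. Choose a full
set $a\supset a_0$ which contains the coordinates of the holes of $p$, the
ordinals $\zeta_{a_p}(\beta)$ for $\beta\in a\sm a_p$, and the ordinals
$C_\alpha(j)$ for $\alpha\in a$ and $j\in J\cap\theta_\alpha$. Replace $p$
by the extension given by Lemma~\ref{lm:ext}. Thus $a_p=a$.

Put $R=a\cap M$. Write $\xi^+=\min(M\sm\xi)$, with $\xi^+=\infty$ if
$M\subset\xi$. The \emph{gap} of $\xi\notin M$ is the interval
$[\sup(M\cap\xi),\xi^+)$. Let $\Sigma$ be the set of limit points of $M$
in $a\sm M$. By fullness, $a\sm M$ is covered by the gaps
$[\sigma,\sigma^+)$ with $\sigma\in\Sigma$. For such $\sigma$ we have
$\sigma^-\in R$, and either $\sigma^+=\infty$, or $\sigma^+\in R$ and
$\sigma\in\Lim C_{\sigma^+}$. We call $(\sigma^-,\sigma)$ the \emph{zone}
of $\sigma$. It is the \emph{top zone} if $\sigma^+=\infty$, and in that
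case $\theta_\sigma=\sup(M\cap\omega_2)$.

Call $K\in\MM_p$ \emph{large} if $M\cap\omega_1\subset K$, and
\emph{small} otherwise. A small $K$ is countable, and $K\cap M\in\gN$ by
Lemma~\ref{lm:basic}(d) or by the closure of $\gN$.

By elementarity we can choose $q\in D\cap\gN$, an order isomorphism
$h:a\to a_q$, and a bijection $K\mapsto K^h$ from $\MM_p$ onto $\MM_q$
that preserves sizes, with the following properties.
\begin{enumerate}[(T1)]
\item $h$ is the identity on $R$, and it preserves cofinalities and the
relation $d(\alpha,\beta)<\nu$. It carries $A_p,u_p,x_p,\HH_p$ onto
$A_q,u_q,x_q,\HH_q$. The set $a_q$ is full for $\MM_q$, and contains
$C_\alpha(j)$ for $\alpha\in a_q$ and $j\in J\cap M\cap\theta_\alpha$.
\item Let $K\in\MM_p$ be small, let $L\in\MM_p$ be countable, and put
$K^-=K\cap M$. Then $\delta_{L^h}$ compares with $\delta_K$ as $\delta_L$
does, and:
\begin{enumerate}[(i)]
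\item if $\delta_K\le\delta_L$, $\alpha\in K^-$ and
$d_{L^h}(\alpha)<\nu\in L^h\cap K^-\cap\omega_2$, then $\alpha\in L^h$;
\item if $\delta_L\le\delta_K$, then $L^h\cap K^-=L\cap K^-$; moreover, if
$\alpha\in L^h$, $\alpha\le\beta\in K^-\cup R$ and
$d(\alpha,\beta)<\nu\in L\cap K^-\cap\omega_2$, then $\alpha\in L\cap M$.
\end{enumerate}
\end{enumerate}
Indeed, (T2) holds with $L$ in place of $L^h$ by (P4) and \eqref{eq:unc},
and its parameters are in $\gN$. In (ii), note that $L$ is small. Observe
that $h$ maps $a\cap[\sigma,\sigma^+)$ into the zone of $\sigma$.

\begin{claim}\label{cl:zone}
Let $K\in\MM_p$ and $\sigma\in\Sigma$.
\begin{enumerate}[\rm(a)]
\item If $\sigma$ or $\theta_\sigma$ is a limit point of $K$, then $K$ is
large and $M\cap\theta_\sigma\subset K$. If $K$ meets the zone of
$\sigma$, then $\sigma$ is a limit point of $K$, and
$M\cap C_\sigma\subset K$.
\item Let $K$ be large. Then $K\cap M\cap\omega_2$ is an initial segment
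of $M\cap\omega_2$. For $\xi\in M\sm K$, the ordinal
$\min((K\cap M)\sm\xi)$, if it exists, has cofinality $\omega_2$. If
$\alpha\in M$ and $d_K(\alpha)<\nu\in K\cap M\cap\omega_2$, then
$\alpha\in K$.
\item If $\alpha\in M$ and $K\cap M\not\subset\alpha$, then
$d_K(\alpha)=d_{K\cap M}(\alpha)$.
\item Let $\sigma^+=\infty$. Suppose that $K$ meets the top zone, or that
$d_K(\alpha)<\nu\in K\cap\theta_\sigma$ for some $\alpha\in M$ in the top
zone. Then $M\subset K$.
\end{enumerate}
\end{claim}

\begin{proof}
(a) Use (F1) and Lemma~\ref{lm:basic}(c),(d). If $M$ is uncountable, then
$\cf\sigma>\omega$, so a model cofinal in $\theta_\sigma$ is uncountable.

(b) If $\gamma\in K\cap M$, then any map from $\omega_1$ to $\gamma$
definable from $\gamma$ sends $M\cap\omega_1$ into $K$. This gives the
first two assertions. The third is (P4) or \eqref{eq:unc}.

(c) Assume that $\alpha\notin K$. The walk from
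$\gamma=\min((K\cap M)\sm\alpha)$ to $\alpha$ lies in $M$. It is routed by
$\min(K\sm\alpha)$ at a step in $K$, and this step can only be $\gamma$.

(d) If $K$ meets the top zone, then $M\cap\omega_2$ and $M\cap C_\sigma$
are included in $K$ by (a). So $M\subset K$. Otherwise
$\min(K\sm\alpha)\in a\sm\sigma$, and the walk from there to $\alpha$ is
routed by $\sigma$. Hence $i_\sigma\le d_K(\alpha)<\nu<\theta_\sigma$. By
(F2) and (a), $K$ is large and $\nu$ lies below an element of
$K\cap M\cap\omega_2$. Then $\alpha\in K$ by (b), a contradiction.
\end{proof}

\begin{claim}\label{cl:P4}
The set $\MM_p\cup\MM_q$ satisfies {\rm(P4)}.
\end{claim}

\begin{proof}
Let $K,L\in\MM_p$ be countable, and let $\nu\in K\cap L^h\cap\omega_2$.

Suppose that $\delta_K\le\delta_{L^h}$, $\alpha\in K$ and
$d_{L^h}(\alpha)<\nu$. Then $K$ is small and $d_M(\alpha)<\nu$. So
$\alpha\in M$ by (P4) or \eqref{eq:unc}, and (T2)(i) gives
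$\alpha\in L^h$.

Suppose that $\delta_{L^h}\le\delta_K$, $\alpha\in L^h$ and
$d_K(\alpha)<\nu$. If $K$ is large, or $\alpha$ is in the top zone, then
$\alpha\in K$ by Claim~\ref{cl:zone}(b) or (d). Otherwise it suffices to
find $\beta\in(K^-\cup R)\sm\alpha$ with $d(\alpha,\beta)<\nu$. For then
(T2)(ii), and (P4) for $K$ and $L$, give $\alpha\in K$.

If $K^-\not\subset\alpha$, use Claim~\ref{cl:zone}(c). If
$K^-\subset\alpha$, put $\gamma=\min(a\sm\alpha)$. Then $K$ misses
$[\alpha,\gamma)$, since otherwise $K\cap M$ would be cofinal in $\gamma$.
Hence $\min(K\sm\alpha)\in a$ and $d(\alpha,\gamma)\le d_K(\alpha)$. Now
$\gamma\in R\cup\Sigma$, and $\beta=\gamma^+$ works.
\end{proof}

\begin{claim}\label{cl:old}
\begin{enumerate}[\rm(a)]
\item A hole $(\alpha,\xi,\zeta)$ respects all members of $\MM_q$ if
$|M|\le\omega_1$ and $M$ does not see it, or if $|M|=\omega_2$ and
$\alpha\notin M$.
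\item All holes in $\HH_p\cup\HH_q$ respect all members of
$\MM_p\cup\MM_q$.
\end{enumerate}
\end{claim}

\begin{proof}
(a) Let $K\in\MM_q$. If $K\subset M$, then $K$ does not see the hole.
Otherwise $M$ is countable and $K$ is not; put $\tau=K\cap\omega_2\in M$.
If $K$ sees the hole, then $\alpha\in K$ and
$d_M(\alpha)\le d(\alpha,\sup K)<\tau$. So $\tau\notin(\xi,\zeta]$, and
hence $\xi,\zeta\in K$.

(b) A hole of $p$ not handled by (a) has its coordinates in $R$, so it is
a hole of $q$.

Now let $(\alpha,\xi,\zeta)\in\HH_q$ be the image of
$(\alpha_0,\xi_0,\zeta_0)\in\HH_p$. Let $K\in\MM_p$ and
$d_K(\alpha)<\nu\in K\cap(\xi,\zeta]$. If $K$ is large and $\zeta\in K$,
then $\alpha,\xi\in K$ by Claim~\ref{cl:zone}(b). So assume otherwise, and
put $\zeta'=\max(R\cap(\zeta+1))$.

If $\zeta\notin R$, then $\zeta$ lies in the zone of some
$\sigma_1<\omega_2$. By Claim~\ref{cl:zone}(a), $\sigma_1$ is not a limit
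point of $K$, so $K$ misses $[\zeta',\sigma_1)$. In either case
$\nu\le\zeta'$, and hence $\zeta'\in(\xi_0,\zeta_0]$. Also
$\zeta'\notin K$ if $K$ is large.

Let $\alpha\in R$. Then $\xi_0,\zeta_0\in M$, either because
$\omega_2\subset M$ or because $M\in\MM_p$ sees the hole of $p$. So the
two holes coincide, and we are done.

Let $\alpha$ lie in the zone of $\sigma$. This is not the top zone, by
Claim~\ref{cl:zone}(d). We show that $d(\alpha,\sigma)<\zeta'$. If $K$
misses the zone, then $d(\alpha,\sigma)\le d_K(\alpha)<\zeta'$. Otherwise
$K$ is large. Take $\eta\in M\cap\Lim C_\sigma$ above $\alpha$, so that
$\eta\in K$, and put $\gamma=\min((K\cap M)\sm\alpha)$. Then
$d(\alpha,\gamma)=d_K(\alpha)<\zeta'$. Also $d(\gamma,\eta)<\zeta'$, since
it belongs to $K\cap M\cap\omega_2$. By (D1),
$d(\alpha,\sigma)=d(\alpha,\eta)<\zeta'$.

Thus $d(\alpha,\sigma^+)<\zeta'$, and (T1) gives $d_M(\alpha_0)<\zeta'$.
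So $M$ sees $(\alpha_0,\xi_0,\zeta_0)$ although $\alpha_0\notin M$. This
contradicts (P5).
\end{proof}

A model of $p$ may demand a point at a level that occurs in neither
condition. We next provide these levels.

Let $\beta\in a_q\sm R$ have cofinality $\omega_2$. Define $Z(\beta)$ to
be the set of ordinals $C_\beta(j)$ such that $j\in J\sm M$,
$\cf j>\omega$, and there is a countable $K\in\MM_p$ (a \emph{witness})
with the following properties: $\beta\in K$, $K$ meets the gap of $j$, and
$M\cap j\not\subset K$. Put
\[
Z=\bigcup\nolimits_\beta Z(\beta),\qquad b=a\cup a_q\cup Z.
\]

A witness $K$ is large by Claim~\ref{cl:zone}(a), so
$K\cap M\cap\omega_2\subset j$. It contains $\sigma^-$, where $\beta$ is
in the zone of $\sigma$. It follows that $\gamma=C_\beta(j)$ lies in the
same zone, and that $\gamma\notin M$. This is not the top zone, by
Claim~\ref{cl:zone}(d). By Lemma~\ref{lm:basic}(b) and (T1),
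$\gamma^+=C_\beta(j^+)\in a_q$.

\begin{claim}\label{cl:Z}
\begin{enumerate}[\rm(a)]
\item Let $\gamma\in Z(\beta)$. Every $K\in\MM_p$ that meets the gap of
$\gamma$ contains $\beta$. This gap meets no $Z(\beta')$ with
$\beta'\ne\beta$. If $K$ is countable and meets $[\gamma,\gamma^+)$, then
$\min(K\sm\gamma)\in Z(\beta)$.
\item Let $K\in\MM_p$ meet the zone of $\sigma$, let $\xi\in a_q\sm K$ lie
in this zone, and put $\beta=\min((K\cap M)\sm\xi)$. Then $\beta\in a_q$
and $\min(K\sm\xi)\in\{\beta\}\cup Z(\beta)$. For $\xi'\in M\cap[\xi,\beta)$
and $\alpha\in(a\cup(K\cap M))\sm\xi$, the ordinal $\beta$ is a step of
the walk from $\alpha$ to $\xi'$.
\end{enumerate}
\end{claim}

\begin{proof}
(a) Let $K_1$ be a witness for $\gamma=C_\beta(j)$, and take
$\eta\in M\cap C_\sigma$ above $\beta$. For $\zeta$ in the gap of $\gamma$
we have $\min((K_1\cap M)\sm\zeta)=\beta$. So $\beta$ is a step of the
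walk from $\eta$ to $\zeta$.

If $\zeta\in K$, then $\eta\in K$ as well, so $\beta\in K$. Next,
$\gamma\in C_{\gamma^+}\subset C_\beta$, so $\beta$ is the last step
before $\gamma$. Taking $\eta$ large enough, the same holds for any
$\beta'$ such that $Z(\beta')$ meets the gap; thus $\beta'=\beta$. The
last assertion follows from Lemma~\ref{lm:basic}(b), since
$\min(K\sm j)\in J$.

(b) The model $K$ is large and $\cf\beta=\omega_2$. By
Lemma~\ref{lm:basic}(a), $\beta$ is a step of the walk to $\xi'$ from any
member of $(K\cap M)\sm\xi$. A walk from $a$ to $\xi'$ is routed by
$\sigma$, and so passes through $\min(C_\sigma\sm\xi')\in K\cap M$. This
proves the last assertion. As $\xi\notin K$, we are not in the top zone.
The walk from $\sigma^+$ to $\xi$ then shows that $\beta\in a_q$.

If $K$ is uncountable, then $\min(K\sm\xi)$ is a step of the walk from
$\beta$ to $\xi$. So it lies in $M$ and equals $\beta$.

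Let $K$ be countable. We have $i=\otp(C_\beta\cap\xi)\in M\sm K$. Put
$j=\min(K\sm i)$, so that $\min(K\sm\xi)=C_\beta(j)$. Assume that
$j<\omega_2$. Then $j\notin M$ and $\cf j>\omega$. Put $i'=\min(a_0\sm i)$.
If $K$ met $[i,i')$, then $K\cap M$ would be cofinal in $i'$, and so
$i\in K$. Hence $j=\min(K\sm i')\in J$, and $K$ witnesses that
$C_\beta(j)\in Z(\beta)$.
\end{proof}

\begin{claim}\label{cl:walk}
Let $\alpha\in b$ and $\xi<\alpha$.
\begin{enumerate}[\rm(a)]
\item If $\xi\in M$, then no step of the walk from $\alpha$ to $\xi$,
except possibly $\alpha$, is in $Z$.
\item If $\xi\in b$, then the walk from $\alpha$ to $\xi$ lies in $b$,
unless $\xi$ is in the top zone and $\alpha$ is above it. If $\xi\in Z$
and $\alpha\notin Z$, then this walk has no step in $(\xi,\xi^+)$.
\item The set $b$ is closed under $\xi\mapsto\min(K\sm\xi)$ for
$K\in\MM_p\cup\MM_q$.
\end{enumerate}
\end{claim}

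\begin{proof}
For (a) and (b), we may replace $\alpha\in Z(\beta)$ by $\beta$. A walk
from $a$ to $\xi\in M\cup Z$ stays in $a$ until it reaches $\xi$, or else
it is routed by $\min(a\sm\xi)\in R\cup\Sigma$. After its first step, a
walk from $\sigma\in\Sigma$ agrees with the walk from $\sigma^+$. In the
top zone it agrees instead with the walk from a large member of
$M\cap\Lim C_\sigma$.

So it remains to consider walks from $M$, and in (b) walks from $a_q$. A
walk from $M$ to $\xi\in M$ lies in $M$, and a walk between members of
$a_q$ lies in $a_q$. A walk from $a_q$ to $\xi\in b\sm M$ is routed by
$\xi^+\in a_q$. The walk from $\xi^+$ to $\xi$ lies in $a$ if $\xi\in a$,
and is $\langle\xi^+,\xi\rangle$ if $\xi\in Z$.

(c) For $K\in\MM_p$ and $\xi\in a\cup a_q$, use fullness and
Claim~\ref{cl:Z}(b). For $K\in\MM_q$ and $\xi\in a_q$, use (T1). In the
remaining cases $\xi\notin M$, and we are done unless $K$ meets
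$[\xi,\xi^+)$.

If so, and $K$ is countable, then $K\in\MM_p$ and Claim~\ref{cl:Z}(a)
applies. If $K\in\MM_p$ is uncountable, then $\xi\in Z$, and
$\min(K\sm\xi)$ is a step of the walk from a member of
$K\cap M\cap a_q$, namely the $\beta$ with $\xi\in Z(\beta)$. If
$K\in\MM_q$ is uncountable, then $\xi^+$ is a limit point of $K$ and
$C_{\xi^+}\subset K$. So $\min(K\sm\xi)$ is a step of the walk from
$\xi^+$ to $\xi$. In both cases use (b).
\end{proof}

We now define a common extension
$r=\langle b,A,u,x,\MM_p\cup\MM_q,\HH\rangle$. The set $\HH$ consists of
$\HH_p\cup\HH_q$ and the following holes.
\begin{enumerate}[(H1)]
\item Let $\beta\in a\sm M$ have uncountable cofinality, and let
$\sigma\in\Sigma\cap(\Lim C_\beta\cup\{\beta\})$. Add a hole
$(\beta,i_\sigma,\zeta)$ with $\zeta\in M\cap\theta_\sigma$ and
$C_\sigma(\zeta)>\max(b\cap\sigma)$.
\item Let $\beta\in a_q\sm R$ have uncountable cofinality, and let
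$\rho\in R\cap\Lim C_\beta$. For each $(\rho,\xi,\zeta)\in\HH_p$ with
$M\cap(\xi,\zeta]=\emptyset$, add $(\beta,\xi,\zeta)$.
\item Let $\gamma=C_\beta(j)\in Z(\beta)$. For each hole
$(\beta,\xi,\zeta)$ from $\HH_q$ or from (H2) with $\zeta<j$, add
$(\gamma,\xi,\zeta)$.
\end{enumerate}

\begin{claim}\label{cl:P5}
Condition {\rm(P5)} holds for $r$. If $C_\beta(j)\in Z(\beta)$, then no
hole in $\HH$ covers $j$ or $j^+$ for $\beta$.
\end{claim}

\begin{proof}
Let $K\in\MM_p$ see a hole of type (H1). By (F2) and
Claim~\ref{cl:zone}(a), $K$ is large and $i_\sigma,\zeta\in K$. Suppose
that $\beta\notin K$. Take a limit ordinal $i\in M\cap\theta_\sigma$ above
$\zeta$, and put $\eta=C_\beta(i)\in M$. Lemma~\ref{lm:hull} gives
$\eta\notin K$. But $d_K(\eta)\le\max\{d(\eta,\beta),d_K(\beta)\}=i$ and
$i+1\in K\cap M$, contrary to Claim~\ref{cl:zone}(b). So the hole respects
$K$. As $\beta\notin M$, Claim~\ref{cl:old}(a) now takes care of $\MM_q$.

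Holes of type (H2) respect $\MM_q$ by Claim~\ref{cl:old}(a). Let
$K\in\MM_p$ see such a hole. If $\beta\notin K$, then by
Lemma~\ref{lm:hull} $\beta$ is a step of the walk from $\min(K\sm\rho)$ to
$\rho$. So $\beta\in a$, which is false. Hence $\beta\in K$. Therefore $K$
is large and contains $\sigma^-\ge\rho$, where $\beta$ is in the zone of
$\sigma$. Since
$\theta_\rho\le\otp(C_\beta\cap\sigma^-)\in K\cap M$, we get
$\theta_\rho\in K$ and $\rho\in K$. So $K$ sees $(\rho,\xi,\zeta)$, and
$\xi,\zeta\in K$.

Let $K_1$ witness that $\gamma=C_\beta(j)\in Z(\beta)$. A hole of $q$
covering $j$ or $j^+$ for $\beta$ would cover the whole gap of $j$. By
Claim~\ref{cl:old}(b) its last coordinate would be in $K_1\cap M$, which
is impossible. For a hole of type (H2), the previous paragraph shows that
$\theta_\rho\in K_1\cap M$, so $\zeta<\theta_\rho<j$. This proves the
second assertion.

Now let $K$ see a hole $(\gamma,\xi,\zeta)$ of type (H3). Suppose that
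$\gamma\notin K$. There is $\xi'\in M$ with $C_\gamma(\zeta)<\xi'<\gamma$.
By Lemma~\ref{lm:hull}, $\gamma$ is a step of the walk to $\xi'$ from
$\min(K\sm\gamma)\in b$. This contradicts Claim~\ref{cl:walk}(a). So
$\gamma\in K$. If $K\in\MM_p$, then $\beta\in K$, and hence
$\xi,\zeta\in K$. If $K\in\MM_q$, then $K$ is uncountable and
$j=\theta_\gamma\in K$, so again $\xi,\zeta\in K$.

Finally, suppose that an initial hole $(\beta,0,\zeta_b(\beta))$ does not
respect $K$. By Lemma~\ref{lm:initial} and Claim~\ref{cl:walk},
$\beta\notin K$ and $K\in\MM_p$, and both $\beta$ and $\max(b\cap\beta)$
are members of $M$ in the top zone. Then $\zeta_b(\beta)\in M$, and
Claim~\ref{cl:zone}(d) gives $\beta\in K$, a contradiction.
\end{proof}

Let $A$ consist of $A_p\cup A_q$ and of a new point $[\gamma,w]$ of level
$\gamma$ for each $\gamma\in Z(\beta)$ and each $w\in A_q$ of level
$\beta$. Put $[\gamma,\bot]=\bot$. Let $x$ extend $x_p\cup x_q$ by
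$x_\gamma=[\gamma,x_\beta]$. We attach auxiliary points to the members of
$A$, using Lemma~\ref{lm:ext}(b).
\begin{itemize}
\item For $s\in A_p\sm A_q$ put $s^q=u_p(s,\pi(s)^+)$, or $s^q=\bot$ if
$\pi(s)^+=\infty$.
\item Let $s\in A_q\sm A_p$ lie in the zone of $\sigma$, and put
$t=u_q(s,\sigma^+)$. Let $s^p\in A_p$ be a point of level $\sigma$,
depending only on $t$, with $u_p(s^p,\sigma^+)=t$. We take $s^p=t|\sigma$
if this point was defined when we extended $p$. If $t=\bot$ or
$\sigma^+=\infty$, put $s^p=\bot$.
\item For $s=[\gamma,w]$ with $\gamma\in Z(\beta)$, let $s^q\in A_q$ be a
point of level $\gamma^+$, depending only on $\gamma^+$ and $w$, with
$u_q(s^q,\beta)=w$. If $w=x_\beta$ we take $s^q=x_{\gamma^+}$. This is
possible by Claim~\ref{cl:P5} and (P6) for $q$.
\end{itemize}
Let $u$ agree with $u_p$ on $A_p\times a$ and with $u_q$ on $A_q\times M$.
For $\alpha>\pi(s)$ put
\[
u(s,\alpha)=
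\begin{cases}
u_q(s^q,\alpha)&\text{if }s\in A_p\sm A_q,\ \alpha\in M,\\
u_p(s^p,\alpha)&\text{if }s\in A_q\sm A_p,\ \alpha\in a,\\
u(s^q,\alpha)&\text{if $s$ is new, }\alpha\notin Z,\ \alpha\ge\pi(s)^+,\\
[\alpha,u(s,\beta)]&\text{if }\alpha\in Z(\beta),
\end{cases}
\]
and let $u(s,\alpha)=\bot$ in all other cases. For $\alpha\in R$ the
clauses agree, by (T1) and (P3) applied to $M\in\MM_p$. When
$|M|=\omega_2$, there is nothing to check. It is immediate that $r$
satisfies the requirements in the definition of $r\le p$ and $r\le q$.

\begin{claim}
Condition {\rm(P3)} holds for $r$.
\end{claim}

\begin{proof}
Let $\gamma$ separate $\xi=\pi(s)$ from $\alpha$. We may assume that
$\alpha\in b$, as otherwise both sides are $\bot$.

\smallskip\noindent\textbf{Case 1.} $s\in A_p\cup A_q$,
$\alpha\notin Z$, and $\gamma$ is a step of the walk.

If $\xi,\alpha\in a$, use (P3) for $p$. If $\xi,\alpha\in M$, use (P3) for
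$q$.

Let $\xi\in a\sm M$ and $\alpha\in M$. The walk is routed by $\xi^+$. If
$\gamma\ge\xi^+$, apply (P3) to $s^q$ in $q$. If $\gamma<\xi^+$, then
$u(s,\gamma)^q=s^q$ by (P3) for $p$.

Let $\xi$ be in the zone of $\sigma$, and $\alpha\in a\sm M$. The walk is
routed by $\sigma$. If $\gamma\ge\sigma$, apply (P3) to $s^p$ in $p$. If
$\gamma<\sigma$, then either we are in the top zone and both sides are
$\bot$, or $\gamma$ separates $\xi$ from $\sigma^+$ and
$u(s,\gamma)^p=s^p$.

\smallskip\noindent\textbf{Case 2.} $s\in A_p\cup A_q$,
$\alpha\in K\sm Z$, and $\gamma=\min(K\sm\xi)$ for a countable model $K$.

If $K\in\MM_q$, then $K\subset M$, and we apply (P3) in $q$ to $s$ or to
$s^q$. So let $K\in\MM_p$.

We first note the following. Suppose that $\alpha\in a_q\sm R$, so that
$K$ is large. Let $t\in A_p\cup A_q$ with $\pi(t)\le\alpha$, and put
$\beta=\min((K\cap M)\sm\pi(t))$. Then
\begin{equation}\label{eq:star}
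u(t,\alpha)=u(u(t,\beta),\alpha).
\end{equation}
Indeed, we may replace $t$ by $t^q$ if $t\notin A_q$. Then $\beta$ is
$\pi(t)$ or has cofinality $\omega_2$, so Case~1 applies.

Let $s\in A_p$. If $\alpha\in a$, use (P3) for $p$. Otherwise apply
\eqref{eq:star} to $s$ and to $u(s,\gamma)$. They give the same $\beta$,
which belongs to $R$ by fullness, and
$u(s,\beta)=u(u(s,\gamma),\beta)$ holds in $p$.

Let $s\in A_q\sm A_p$ lie in the zone of $\sigma$, and suppose that $K$
misses this zone. Then $\gamma=\min(K\sm\sigma)$. We have
$u(s,\alpha)=u(s^p,\alpha)$, by definition if $\alpha\in a$ and by
\eqref{eq:star} otherwise. So the previous paragraph, applied to $s^p$,
gives the result.

Suppose that $K$ meets the zone. Take $\beta$ as in Claim~\ref{cl:Z}(b),
and put $w=u(s,\beta)$. Then $\alpha\ge\beta$, and
$u(s,\alpha)=u(w,\alpha)$ by Case~1. We are done if $\gamma=\beta$.
Otherwise $\gamma\in Z(\beta)$ and $u(s,\gamma)=[\gamma,w]$. Claim
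\ref{cl:Z}(b) and Case~1, now applied to $[\gamma,w]^q$, give
$u([\gamma,w],\alpha)=u(w,\alpha)$.

\smallskip\noindent\textbf{Case 3.} $s=[\xi,w]$ and $\alpha\notin Z$.

If $\gamma\ge\xi^+$, apply Cases 1 and 2 to $s^q$. Otherwise, by Claims
\ref{cl:walk}(b) and \ref{cl:Z}(a), $\gamma$ belongs to the same
$Z(\beta)$ as $\xi$. Then $u(s,\gamma)=[\gamma,w]$ and
$[\gamma,w]^q=s^q$.

\smallskip\noindent\textbf{Case 4.} $\alpha\in Z(\beta)$.

We have $\alpha\in\Lim C_\beta$, and every countable model of $r$
containing $\alpha$ contains $\beta$. So $\gamma$ separates $\xi$ from
$\beta$. By the previous cases,
\[
u(s,\alpha)=[\alpha,u(s,\beta)]=[\alpha,u(u(s,\gamma),\beta)]
=u(u(s,\gamma),\alpha).\qedhere
\]
\end{proof}

\begin{claim}
Condition {\rm(P6)} holds for $r$.
\end{claim}

\begin{proof}
Let $i$ be uncovered for $\beta$. Put $\eta=C_\beta(i)$ and
$\gamma=\min(b\sm\eta)$. If $\beta$ and $\gamma$ are both in $a$, or both
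in $a_q$, then we use (P6) for $p$ or for $q$.

Let $\beta\in a\sm M$ and $\gamma\notin a$. Then $\eta$ and $\gamma$ lie
in the zone of some $\sigma$, and $\sigma\in\Lim C_\beta\cup\{\beta\}$ by
(F1). So $i$ is covered by a hole of type (H1), and this case does not
occur.

Let $\beta\in a_q$ and $\gamma\notin a_q$. Then
$\gamma^+=\min(a_q\sm\eta)$, so $u(x_{\gamma^+},\beta)=x_\beta$. It
suffices to show that $(x_\gamma)^q=x_{\gamma^+}$. For $\gamma\in Z$ this
holds by definition.

So let $\gamma\in a\cap[\sigma,\rho)$, where $\rho=\sigma^+$. We may
assume that $\beta\notin R$. As $a_q$ is full and misses $[\eta,\rho)$, we
have $\rho\in\Lim C_\beta$. Every hole $(\rho,\xi,\zeta)\in\HH_p$ respects
$M$. So no such hole covers $\theta_\sigma$, and if it covers an index
above $\theta_\sigma$, then $M\cap(\xi,\zeta]=\emptyset$.

If $\eta\le\sigma$, then $\gamma=\sigma$, and we apply (P6) in $p$ to
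$\rho$ and $\theta_\sigma$. If $\eta>\sigma$, then by (H2) the index $i$
is uncovered for $\rho$ in $p$, and we apply (P6) to $\rho$ and $i$. In
both cases $u_p(x_\gamma,\rho)=x_\rho$, as required.

Finally, let $\beta\in Z(\beta')$ and $\gamma<\beta$. By (H3) and
Claim~\ref{cl:P5}, $i$ is uncovered for $\beta'$. So
$u(x_\gamma,\beta')=x_{\beta'}$, and
$u(x_\gamma,\beta)=[\beta,x_{\beta'}]=x_\beta$.
\end{proof}

Thus $r\in P$ extends both $p$ and $q$, and Lemma~\ref{lm:amalg} is
proved.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:tight}]
Give $\infty$ the level $\omega_3$, and put $U(\infty)=X\cup\{\infty\}$.
Let $V_p(\infty)$ consist of $\infty$ and the points $s$ with
$\up(s)\cap A_p=\emptyset$.

Suppose that a set $Y\subset X\cup\{\infty\}$ includes the closure of each
of its countable subsets but is not closed. Take $z\in\overline Y\sm Y$ of
least level. Choose a clopen neighbourhood $V\subset U(z)$ of $z$ for
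which $\gamma=\sup\{\pi(y)+1:y\in Y\cap V\}$ is least. Then
$\gamma\le\pi(z)$.

If $\cf\gamma\le\omega$, then $Y\cap V$ has a countably infinite subset
all of whose accumulation points have level $\ge\gamma$. (For successor
$\gamma$ this uses the minimality of $\gamma$.) Such an accumulation point
would belong to $Y\cap V$, which is impossible. So $\cf\gamma>\omega$.

Let $p_0$ force all this about a name $\dot Y$, and let it decide $z$, $V$
and $\gamma$. Take a countable suitable $\gN$ containing these objects,
and put $M=\gN\cap\omega_3$. Let $p\le p_0$ be any condition with
$M\in\MM_p$ and $z\in A_p\cup\{\infty\}$. We shall extend $p$ to force
that $V_p(z)$ meets $\dot Y\cap(M\times\omega)$. This puts $z$ in the
closure of a countable subset of $Y$, a contradiction.

Choose $p_1\le p$ and $y\in A_{p_1}$ such that
$\sup(M\cap\gamma)<\pi(y)<\gamma$ and $p_1\Vdash y\in\dot Y\cap V$. Put
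$t=u_{p_1}(y,\gamma)$ if $\gamma<\omega_3$, and $t=\bot$ otherwise.

Suppose that $t\ne\bot$ and $\gamma<\pi(z)$. By the choice of $z$, the set
$Y\cap V\cap U(t)$ is compact. Its points have levels below $\gamma$, so
their levels are bounded below $\gamma$. As $t\in\gN$ and $p$ is
$(\gN,P)$-generic, there is such a bound in $M$. This contradicts
$y\in U(t)$.

If $z\ne\infty$, then $y\in U(z)$, and $t\ne\bot$ by (P3) applied to $M$.
So either $t=z$, or $z=\infty$ and $t=\bot$.

Now carry out the construction of Lemma~\ref{lm:amalg} for $p_1$. By
elementarity we may require in addition that $q\Vdash y'\in\dot Y$, where
$y'$ is the copy of $y$ under $h$. In the amalgam $r$, the point $(y')^p$
is $z|\sigma$ with $\sigma=\sup(M\cap\gamma)$ if $z\neq\infty$, and it is
$\bot$ if $z=\infty$. Hence $r$ forces that
$y'\in V_p(z)\cap\dot Y\cap(M\times\omega)$.
\end{proof}

This completes the proof of Theorem~\ref{tm:force}.

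\end{document}
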